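\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Thm*}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\be}{\mathbf{e}}
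\newcommand{\Uaff}{U_q(\widehat{\mathfrak{sl}}_n)}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\eu}{eu}

\title[Log-concavity of multiplicities in simple modules]
{Log-concavity of multiplicities in simple modules\\ over $\Uaff$ and $\fgl(m|n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the normalized character of every finite-dimensional simple $\Uaff$-module is Lorentzian, and that the multiplicities in its restriction to $U_q(\fsl_n)$ are log-concave along roots. We also establish the Lorentzian property for every simple $\fgl(m|n)$-module with integral highest weight. The proofs use the polarization in the decomposition theorem for a convolution of two Schubert varieties.
\end{abstract}

\maketitle

\section{Introduction}

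Let $V(\nu)$ be the finite-dimensional simple $\fsl_n$-module with highest weight $\nu$. Huh, Matherne, M\'esz\'aros and St.~Dizier \cite{HMMS} proved that its character becomes a Lorentzian polynomial, in the sense of Br\"and\'en and Huh \cite{BH}, once each monomial $x^\alpha$ is divided by $\alpha!$. It follows that the weight multiplicities of $V(\nu)$ are log-concave along roots. This is a special case of Okounkov's log-concavity conjecture for Littlewood--Richardson coefficients \cite{Ok}, whose general form is false \cite{CDW}.

It was conjectured in \cite[Section 3]{HMMS} that the same property holds for skew Schur polynomials, and for the characters of all simple $\fsl_n$-modules with integral highest weight. The first conjecture has been proved by Zhang \cite{Zh} and by Nguyen-Dang \cite{ND}. In the direction of the second, the property is known for Verma modules \cite{HMMS} and for parabolic Verma modules \cite{KMS}. Hiep and Nguyen-Dang \cite{HN} conjectured it for supersymmetric Schur polynomials, and proved it for the shapes where these polynomials factorize.

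These polynomials belong to two much larger families. Skew Schur polynomials are characters of particular simple modules over the quantum affine algebra $\Uaff$, and supersymmetric Schur polynomials are characters of particular simple modules over the Lie superalgebra $\fgl(m|n)$. It is therefore natural to ask whether log-concavity holds for all the simple modules in these families. The difficulty is that their characters are alternating sums of Kazhdan--Lusztig polynomials, which are infinite sums in the super case. The earlier proofs start instead from a product formula or from the class of an irreducible variety. We answer the question for both families.

\begin{Thm*}\
\begin{enumerate}
\item[(i)] Let $V$ be a finite-dimensional simple $\Uaff$-module. Then its normalized character is Lorentzian. Moreover, the multiplicities of simple $U_q(\fsl_n)$-modules in $V$ satisfy
\[ [V:V(\nu)]^2\ge [V:V(\nu+\alpha)]\,[V:V(\nu-\alpha)]\]
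for every dominant weight $\nu$ and every root $\alpha$.
\item[(ii)] Let $L$ be a simple $\fgl(m|n)$-module with integral highest weight, with respect to any Borel subalgebra. Then every normalized shift of its character is Lorentzian. In particular, its weight multiplicities are log-concave along all even and odd roots.
\end{enumerate}
\end{Thm*}

Part (i) covers, among others, all tensor products of Kirillov--Reshetikhin modules or of evaluation modules, because these are simple for generic spectral parameters. Part (ii) covers atypical modules of finite or infinite dimension. Its purely even case is the conjecture of \cite{HMMS} on highest weight modules, and its polynomial case is the conjecture of \cite{HN}.

Both character formulas can be written in terms of one linear functional $\phi_\gamma$, attached to a simple highest weight module over some $\fgl_r$. We pass to a larger group $GL_N$ and realize $\phi_\gamma$ through a pairing $f\mapsto\langle v,fv\rangle$. Here $v$ is a class in the intersection cohomology of a convolution of two Schubert varieties. It is supported on one fiber of the convolution map, and among the classes with this support it spans the lowest degree. Since that degree is one-dimensional, the polarization on the direct image yields a Hodge index theorem for $\phi_\gamma$, as though $\phi_\gamma$ were integration over an irreducible variety.

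The class $v$ is a geometric form of a leading coefficient in Lusztig's theory of cells \cite{Lu}, and the formula for its self-intersection is of the kind found by Joseph for Goldie rank polynomials \cite{Jo}. The Lefschetz theory of convolutions is studied for Soergel bimodules in \cite{EW}. Our passage from a Hodge index theorem to the Lorentzian property follows \cite[Section 4]{BH}. Chern classes of positive vector bundles are applied to Schur polynomials in \cite{HMMS,RT}.

Section \ref{sec:pre} collects the facts we need on Lorentzian polynomials, characters and intersection cohomology. The results are stated precisely in Subsection \ref{ss:statement}. In Subsections \ref{ss:reduction}--\ref{ss:superproof} we deduce them from a proposition on Chern classes. That proposition is proved in Subsections \ref{ss:class} and \ref{ss:index}.

\section{Preliminaries}\label{sec:pre}

\subsection{Lorentzian polynomials}\label{ss:lor}

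For an integer vector $\alpha=(\alpha_1,\dots,\alpha_k)$ and $u\in\fS_k$, put $|\alpha|=\sum_i\alpha_i$ and $\alpha u=(\alpha_{u(1)},\dots,\alpha_{u(k)})$. The unit vectors are denoted by $\be_i$, and the coefficient of $t^\alpha$ in $f$ by $[t^\alpha]f$. The \emph{normalization} of a formal Laurent series is
\[ \cN\Big(\sum_{\alpha\in\Z^k}c_\alpha x^\alpha\Big)=\sum_{\alpha\in\Z_{\ge0}^k}c_\alpha\frac{x^\alpha}{\alpha!},\qquad \alpha!=\prod_i\alpha_i!.\]

A homogeneous polynomial of degree $d$ with nonnegative coefficients is \emph{Lorentzian} if its support is M-convex and each of its partial derivatives of order $d-2$ is a quadratic form with at most one positive eigenvalue. We allow the zero polynomial. The condition on the support holds automatically when all coefficients in degree $d$ are positive.

By \cite[Sections 2 and 4]{BH}, the Lorentzian property is preserved by limits, by partial derivatives, and by setting a variable equal to zero. If $\sum c_\alpha x^\alpha/\alpha!$ is Lorentzian, then
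\begin{equation}\label{eq:lc}
c_\alpha^2\ge c_{\alpha+\be_i-\be_j}\,c_{\alpha-\be_i+\be_j}.
\end{equation}
For a polynomial $f$ and a monomial $x^\alpha$, the polynomial $\cN(f)$ is Lorentzian if and only if $\cN(x^\alpha f)$ is \cite[Section 2]{HMMS}.

We shall twice use the following elementary fact.

\begin{Lem}\label{lem:alt}
Divide the variables $t_1,\dots,t_k$ into consecutive blocks, and let $W'$ be the corresponding Young subgroup. Let $\Delta'$ be the product of the $t_i-t_j$ over all $i<j$ in a common block, and put $a'=\deg\Delta'$. If $\omega=\sum c_it_i$ with $c_1>\dots>c_k$, then $\sum_{u\in W'}\sgn(u)\,u(\omega^{a'})$ is a positive multiple of $\Delta'$.
\end{Lem}

\begin{proof}
The sum is alternating of degree $a'$, so it is a multiple of $\Delta'$. If $t^\kappa$ is the lexicographically leading monomial of $\Delta'$, its coefficient in the sum is $(a'!/\kappa!)\,\Delta'(c)>0$.
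\end{proof}

\subsection{Kazhdan--Lusztig functionals}\label{ss:KL}

For $\gamma\in\Z^r$, let $M_\gamma$ and $L_\gamma$ be the Verma module and the simple module over $\fgl_r$ with highest weight $\gamma-(r-1,\dots,1,0)$. Write
\[ \ch L_\gamma=\sum_\beta p_{\gamma\beta}\ch M_\beta.\]
Then $p_{\gamma\gamma}=1$, and every other $\beta$ in the sum is a rearrangement of $\gamma$ which is lexicographically smaller. For $\gamma\in\Z^r_{\ge0}$ we define
\[ \phi_\gamma(f)=\sum_\beta p_{\gamma\beta}\,[t^\beta]f\qquad(f\in\Q[t_1,\dots,t_r]).\]
Let $\bar\gamma$ be the nondecreasing rearrangement of $\gamma$, and let $w\in\fS_r$ be the shortest element with $\gamma=\bar\gamma w$. The Kazhdan--Lusztig character formula and translation to the walls \cite[Chapters 7 and 8]{Hu} give
\begin{equation}\label{eq:KL}
\phi_\gamma(f)=\sum_{u\le w}(-1)^{\ell(w)-\ell(u)}P_{u,w}(1)\,[t^{\bar\gamma u}]f.
\end{equation}

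\subsection{Characters of simple $\Uaff$-modules}

Let $q\in\C^\times$ not be a root of unity. All modules are assumed to be of type $1$. We identify the weights of $\fsl_n$ with the Laurent monomials in $x_1,\dots,x_n$ modulo $x_1\cdots x_n=1$. The character of a finite-dimensional simple $\Uaff$-module $V$ is then represented by a homogeneous polynomial $\chi_V(x)$, which is unique up to a power of $x_1\cdots x_n$. Let $e_k$ denote the elementary symmetric polynomial, with $e_k=0$ for $k<0$.

The following formula goes back to \cite{GV,AS}. We use it in the form given in \cite[Theorem 1.3]{CDFL}.

\begin{Prop}\label{prop:affchar}
For every finite-dimensional simple $\Uaff$-module $V$, there exist $r\ge1$, $\gamma\in\Z_{\ge0}^r$ and integers $\mu_1\ge\dots\ge\mu_r\ge0$ such that one may take
\[ \chi_V(x)=\sum_\beta p_{\gamma\beta}\prod_{i=1}^r e_{\beta_i-\mu_i}(x_1,\dots,x_n).\]
\end{Prop}

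Here $V$ corresponds to the segments $[\mu_i,\gamma_i-1]$, and the coefficients in \cite{CDFL} are those of \eqref{eq:KL}, reindexed by the longest element of $\fS_r$. The formula is stated there for the subcategories $\mathcal C_\ell$ of \cite{HL}, and this suffices. Indeed, any $V$ is a tensor product of spectral shifts of simple modules in these subcategories \cite[Section 3]{HL}. A tensor product of two simple modules is simple for all but finitely many relative shifts. Shifting the factors therefore produces a simple module in some $\mathcal C_\ell$ with the same restriction to $U_q(\fsl_n)$ as $V$.

\subsection{Characters of simple $\fgl(m|n)$-modules}\label{ss:super}

Put $k=m+n$. Fix an ordered homogeneous basis of $\C^{m|n}$, and call $i\in\{1,\dots,k\}$ even or odd according to the parity of the $i$-th basis vector. Set $\theta_i=1$ for even $i$ and $\theta_i=-1$ for odd $i$. We use the Borel subalgebra of upper triangular matrices. Varying the order of the parities gives all Borel subalgebras up to conjugacy.

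For $\lambda\in\Z^k$, let $M(\lambda)$ and $L(\lambda)$ be the Verma module and the simple module with highest weight $\lambda$. Write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of roots $\be_i-\be_j$ with $i<j$. Then
\begin{equation}\label{eq:verma}
\ch M(\lambda)=x^\lambda\prod_{i<j,\ \theta_i=\theta_j}(1-x_j/x_i)^{-1}\prod_{i<j,\ \theta_i\ne\theta_j}(1+x_j/x_i),
\end{equation}
and there are unique integers $b_{\lambda\mu}$ with $\ch L(\lambda)=\sum_{\mu\le\lambda}b_{\lambda\mu}\ch M(\mu)$.

Define integers $\varrho_i$ by $\varrho_1=0$ and $\varrho_i-\varrho_{i+1}=(\theta_i+\theta_{i+1})/2$, and put $a_i(\mu)=\theta_i\mu_i+\varrho_i$. For $K\in\Z_{>0}$, let
\[ \Lambda_K=\{\mu\in\Z^k\mid -K\le a_i(\mu)\le K\text{ for all }i\}.\]
To $\mu\in\Lambda_K$ we attach a vector $\hat\mu\in\Z_{\ge0}^{m+2Kn}$ consisting of $k$ consecutive blocks:
\begin{itemize}
\item for even $i$, the $i$-th block is the single entry $K+a_i(\mu)$;
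\item for odd $i$, it is the sequence $(2K,\dots,1,0)$ with the entry $K+a_i(\mu)$ removed.
\end{itemize}
Let $W'$ be the Young subgroup of these blocks.

The next statement is the truncated form of the super Kazhdan--Lusztig theorem of Cheng, Lam and Wang \cite{CLW}, as proved by Brundan, Losev and Webster \cite[Sections 2 and 3]{BLW}.

\begin{Prop}\label{prop:superchar}
For $\lambda\in\Lambda_K$ we have the following identity of $\fgl_{m+2Kn}$-characters:
\[ \ch L_{\hat\lambda}=\sum_{\mu\in\Lambda_K}b_{\lambda\mu}\sum_{u\in W'}\sgn(u)\ch M_{\hat\mu u}.\]
\end{Prop}

In the language of \cite{BLW}, the set $\Lambda_K$ is a coideal in an ideal of the weight poset. The associated highest weight subquotient of category $\cO$ is equivalent to a sum of blocks of parabolic category $\cO$ for $\fgl_{m+2Kn}$, with $\mu$ corresponding to $\hat\mu$. The inner sum above is the character of a parabolic Verma module, so the identity expresses the equality of the inverse decomposition matrices.

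\subsection{Intersection cohomology and its polarization}\label{ss:IH}

Varieties are complex, and cohomology has rational coefficients. Let $Z$ be an irreducible closed subvariety of codimension $c$ in a smooth connected projective variety $M$. We denote by $\cI_Z$ its intersection complex, regarded as a complex on $M$ and normalized to be $\Q$ in degree $0$ on the smooth locus of $Z$. Verdier duality gives
\begin{equation}\label{eq:dual}
H^{2\dim Z-i}(M,\cI_Z\otimes\cI_Z)^*\cong\Hom(\cI_Z\otimes\cI_Z,\Q_M[2c+i])\cong\Hom(\cI_Z,\cI_Z[i]).
\end{equation}
Since $\cI_Z[\dim Z]$ is a simple perverse sheaf, this space is zero for $i<0$ and one-dimensional for $i=0$. Let
\[ m_Z\colon\cI_Z\otimes\cI_Z\to\Q_M[2c]\]
be the unique morphism given by the Thom class on the smooth locus. It defines a product $u\cdot u'\in H^*(M)$ for $u,u'\in IH^*(Z)$, and $\langle u,u'\rangle=\int_Mu\cdot u'$ is the Poincar\'e pairing. The pair $(\cI_Z,m_Z)$ is compatible with external products, smooth pullbacks, and restriction to smooth subvarieties transverse to a Whitney stratification (see \cite{GM}).

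Now let $\pi\colon Y\to M$ be a morphism, where $Y$ is irreducible and projective of even dimension, and let $o\in M$. Put $\cK=R\pi_*\cI_Y[\dim Y]$ and
\[ A^i=\Hom(\Q_o,\cK[i]),\qquad H^i=\Hom(\Q_o,{}^p\mathcal H^i(\cK)).\]
Thus $A^i$ is the intersection cohomology of $Y$ in degree $\dim Y+i$ with supports in $\pi^{-1}(o)$. The space $H^i$ is the summand of the perverse cohomology sheaf supported at $o$. We need the following part of the decomposition theorem and the relative Hodge--Riemann relations \cite[Th\'eor\`eme 5.3.1]{Sa}; see also \cite{BBD,dCM}.

\begin{Prop}\label{prop:HR}\
\begin{enumerate}
\item[(i)] The natural maps $A^i\to H^i$ are surjective and commute with multiplication by Cartier divisor classes. The Poincar\'e pairing $A^{-i}\times A^i\to\Q$ descends to a perfect pairing $H^{-i}\times H^i\to\Q$.
\item[(ii)] Each $H^i$ is a pure Hodge structure of weight $\dim Y+i$, and Cartier divisor classes act with type $(1,1)$.
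\item[(iii)] There is a sign $\varepsilon$ with the following property. If $D$ is any $\pi$-ample rational divisor class, $i\ge0$, and $u\in H^{-2i}$ is a nonzero rational Hodge class with $D^{2i+1}u=0$, then $\varepsilon(-1)^i\langle u,D^{2i}u\rangle>0$.
\end{enumerate}
\end{Prop}

\section{Main theorems}

\subsection{Statement of the results}\label{ss:statement}

From now on $V(\nu)$ denotes the simple $U_q(\fsl_n)$-module with dominant highest weight $\nu$. We put $[V:V(\nu)]=0$ when $\nu$ is not dominant.

\begin{Thm}\label{thm:aff}
Let $V$ be a finite-dimensional simple $\Uaff$-module.
\begin{enumerate}
\item[(i)] The polynomial $\cN(\chi_V)$ is Lorentzian.
\item[(ii)] For every dominant weight $\nu$ and every root $\alpha$ of $\fsl_n$,
\[ [V:V(\nu)]^2\ge[V:V(\nu+\alpha)]\,[V:V(\nu-\alpha)].\]
\end{enumerate}
\end{Thm}

\begin{Thm}\label{thm:super}
For every order of the parities and all $\lambda,\delta\in\Z^{m+n}$, the polynomial $\cN(x^\delta\ch L(\lambda))$ is Lorentzian.
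\end{Thm}

By \eqref{eq:lc}, with $\delta$ large in the super case, the weight multiplicities of $V$ and of $L(\lambda)$ are log-concave along every root. Supersymmetric Schur polynomials occur among the $\ch L(\lambda)$ by \cite{BR}, so Theorem \ref{thm:super} contains the conjecture of \cite{HN}.

\subsection{Reduction to a statement on Chern classes}\label{ss:reduction}

Fix $\gamma\in\Z_{\ge0}^r$. Put $N=|\gamma|+r$ and $G=GL_N(\C)$, and let $\cB$ be the variety of complete flags in $\C^N$. Let $\cV_1\subset\dots\subset\cV_N$ be the tautological bundles, and put $\cQ_i=\cV_N/\cV_i$. We evaluate polynomials in $t_1,\dots,t_N$ in $H^*(\cB)$ by setting $t_i=c_1((\cV_i/\cV_{i-1})^*)$. Pullbacks of classes and bundles are usually omitted from the notation.

Call a vector bundle on a $G$-variety \emph{admissible} if it is $G$-equivariant and globally generated. Write $c(\cE;x)=\sum_ic_i(\cE)x^i$. The bundles $\cV_i^*$ and $\cQ_i$ are admissible, and
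\begin{equation}\label{eq:chern}
c(\cV_i^*;x)=\prod_{l\le i}(1+t_lx),\qquad c(\cQ_i;x)=\prod_{l\le i}(1-t_lx)^{-1}.
\end{equation}
A linear form $\sum c_it_i$ with integers $c_1\ge\dots\ge c_N$ is the first Chern class of an admissible line bundle.

Both theorems will follow from the next proposition.

\begin{Prop}\label{prop:key}
There is a linear form $\Phi\colon H^*(\cB)\to\Q$, vanishing outside degree $2|\gamma|$, with the following properties.
\begin{enumerate}
\item[(i)] $\Phi(f)=\phi_\gamma(f)$ for all $f\in\Q[t_1,\dots,t_r]$.
\item[(ii)] Let $X$ be a smooth connected projective $G$-variety and $\rho\colon X\to\cB$ an equivariant morphism. Let $\cE_1,\dots,\cE_s$ be admissible bundles on $X$, and let $\Omega$ be a product of Chern classes of admissible bundles on $X$. Then
\[ \cN\Big(\Phi\rho_*\big(\Omega\,c(\cE_1;x_1)\cdots c(\cE_s;x_s)\big)\Big)\]
is Lorentzian.
\end{enumerate}
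\end{Prop}

\subsection{Proof in the quantum affine case}

Choose $\gamma$ and $\mu$ as in Proposition \ref{prop:affchar}. By Proposition \ref{prop:key} (i) and \eqref{eq:chern},
\begin{equation}\label{eq:chi}
\chi_V(x)=\phi_\gamma\Big(t^\mu\prod_{i=1}^r\prod_{j=1}^n(1+t_ix_j)\Big)=\Phi\Big(t^\mu\prod_{j=1}^nc(\cV_r^*;x_j)\Big).
\end{equation}
Since $\mu$ is a partition, $t^\mu$ is a product of the classes $c_i(\cV_i^*)=t_1\cdots t_i$. Theorem \ref{thm:aff} (i) is therefore the case $X=\cB$ of Proposition \ref{prop:key} (ii).

We turn to (ii). For a partition $\nu$ with at most $n$ parts, let $m_\nu$ be the coefficient of the Schur polynomial $s_\nu$ in $\chi_V$. We must prove that $m_\nu^2\ge m_{\nu+\alpha}m_{\nu-\alpha}$, where $\alpha=\be_i-\be_j$ with $i<j\le n$. We may assume that $|\nu|=\deg\chi_V$ and that $\nu\pm\alpha$ are both partitions, since otherwise the right-hand side vanishes. By \eqref{eq:chi} and the dual Cauchy identity,
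\[ m_\nu=\Phi\big(t^\mu s_{\nu'}(t_1,\dots,t_r)\big),\]
where $\nu'$ is the conjugate partition.

Let $\cS=\cQ_r^*\oplus\cO^{\oplus n}$. It is a subbundle, of some rank $k\ge n$, of the trivial bundle with fiber $U=(\C^N)^*\oplus\C^n$. Since $c(\cS;x)^{-1}=c(\cV_r^*;x)$, the Schur polynomial $s_\nu$ in the Chern roots of $\cS^*$ equals $s_{\nu'}(t_1,\dots,t_r)$.

Let $\mathrm{Fl}(\cS)\to\cB$ be the bundle of complete flags $\cU_1\subset\dots\subset\cU_k=\cS$, and put
\[ \xi_l=c_1((\cU_l/\cU_{l-1})^*),\qquad d_l=\nu_l+k-l\qquad(1\le l\le k).\]
The Gysin formula for a flag bundle shows that $\prod_l\xi_l^{d_l}$ pushes forward to $s_{\nu'}(t_1,\dots,t_r)$. The same holds with $\nu\pm\alpha$ in place of $\nu$. Because $\nu\pm\alpha$ are partitions, we have
\begin{equation}\label{eq:gaps}
d_j\ge1,\qquad d_l\ge d_{l+1}+2\ \text{ if }l+1\in\{i,j\},\qquad d_i\ge d_j+3\ \text{ if }j=i+1.
\end{equation}

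Take a vector space $U'$ of dimension $d_1+2$ with trivial $G$-action. Fix a complete flag in it, and let $U'(c)$ be the member of codimension $c$. For $l\in\{i,j\}$, let $\PP_l\cong\PP^2$ be the space of lines in $U'(d_l-1)/U'(d_l+2)$, with hyperplane class $h_l$. Put
\[ X=\mathrm{Fl}(\cS)\times\PP_i\times\PP_j.\]
We define subbundles $\cF_l$ of the trivial bundle $U'\otimes\cO_X$. For $l\in\{i,j\}$, let $\cF_l$ be the preimage in $U'(d_l-1)$ of the tautological line. For the other $l$, let $\cF_l=U'(d_l)$. By \eqref{eq:gaps} we have $\cF_1\subset\dots\subset\cF_k$. For $l\in\{i,j\}$, the bundle $U'/\cF_l$ is admissible of rank $d_l+1$, with total Chern class $1+h_l+h_l^2$.

The linear maps $U\to U'$ sending $\cU_l$ into $\cF_l$ for every $l$ form a subbundle of $\Hom(U,U')\otimes\cO_X$. The quotient $\cE$ is admissible. Imposing the conditions successively for $l=1,\dots,k$, we see that $\cE$ has a filtration with subquotients $\Hom(\cU_l/\cU_{l-1},U'/\cF_l)$. Hence
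\[ c_{\mathrm{top}}(\cE)=\prod_{l\ne i,j}\xi_l^{d_l}\prod_{l=i,j}\big(\xi_l^{d_l+1}+h_l\xi_l^{d_l}+h_l^2\xi_l^{d_l-1}\big).\]
Integrating over $\PP_i\times\PP_j$ and then over the fibers of $\mathrm{Fl}(\cS)$, we obtain
\[ \Phi\rho_*\big(t^\mu c_{\mathrm{top}}(\cE)\,c(U'/\cF_i;x_1)\,c(U'/\cF_j;x_2)\big)=m_{\nu+\alpha}x_1^2+m_\nu x_1x_2+m_{\nu-\alpha}x_2^2.\]
The terms of other degrees in $x$ vanish because $\Phi$ is concentrated in one degree. Proposition \ref{prop:key} (ii) and \eqref{eq:lc} now give Theorem \ref{thm:aff} (ii).

\subsection{Proof in the super case}\label{ss:superproof}

We use the notation of Subsection \ref{ss:super}. Take $K$ with $\lambda\in\Lambda_K$, and apply Proposition \ref{prop:key} with $r=m+2Kn$ and $\gamma=\hat\lambda$. Let $T_i$ be the set of variables in the $i$-th block, and put $r_i=|T_1|+\dots+|T_i|$. Define
\[ \cE_i=\cQ_{r_i},\quad g_i(z)=(1-z)^{-1}\quad(i\text{ even}),\qquad \cE_i=\cV_{r_i}^*,\quad g_i(z)=1+z\quad(i\text{ odd}).\]
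By \eqref{eq:chern}, the product $\prod_ic(\cE_i;x_i)$ is represented by the $W'$-invariant series
\[ f=\prod_{i=1}^k\prod_{t\in T_i}G_i(t),\qquad G_i(z)=\prod_{j\ge i}g_j(zx_j).\]
Let $\Delta'$ and $a'$ be as in Lemma \ref{lem:alt}, and put $\omega=\sum_{l\le r}(r-l)t_l$. That lemma and Proposition \ref{prop:superchar} show that $\phi_{\hat\lambda}(\omega^{a'}f)$ is a positive multiple of
\[ F_K(x)=\sum_{\mu\in\Lambda_K}b_{\lambda\mu}\,[t^{\hat\mu}](\Delta'f).\]
Therefore $\cN(F_K)$ is Lorentzian, by Proposition \ref{prop:key} with $X=\cB$ and $\Omega=\omega^{a'}$.

We compute $[t^{\hat\mu}](\Delta'f)$ block by block. Put $\tau_i=K+\theta_i\varrho_i$. If $i$ is even, the $i$-th block of $\hat\mu$ is the entry $\mu_i+\tau_i$, and it contributes $[z^{\mu_i+\tau_i}]G_i(z)$. If $i$ is odd, the block is the sum of $(2K-1,\dots,1,0)$ and the one-column partition $(1^{\mu_i+\tau_i})$. It contributes the coefficient of the corresponding Schur polynomial in $\prod_{t\in T_i}G_i(t)$. By the Cauchy and Jacobi--Trudi identities, this coefficient is $[z^{\mu_i+\tau_i}]G_i(-z)^{-1}$. In both cases the contribution is
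\[ [z^{\mu_i+\tau_i}]\ \frac1{1-zx_i}\prod_{j>i,\ \theta_j=\theta_i}\frac1{1-zx_j}\prod_{j>i,\ \theta_j\ne\theta_i}(1+zx_j).\]
Compare this with \eqref{eq:verma}. The polynomial $[t^{\hat\mu}](\Delta'f)$ is obtained from $x^\tau\ch M(\mu)$ by keeping, for each $i$, only the terms of total degree at most $\mu_i+\tau_i$ in the ratios $x_j/x_i$ with $j>i$.

Now fix $\delta$. There are finitely many $\xi\in\Z^k$ with $\xi+\delta\in\Z_{\ge0}^k$ and $|\xi|=|\lambda|$. For such a $\xi$, only the finitely many $\mu$ with $\xi\le\mu\le\lambda$ contribute to $[x^{\xi+\tau}]F_K$ or to $[x^\xi]\ch L(\lambda)$. Take $K$ so large that all these $\mu$ lie in $\Lambda_K$, that each $\mu_i+\tau_i$ exceeds the height of $\mu-\xi$, and that $\tau-\delta\in\Z_{\ge0}^k$. Then the truncation has no effect on these coefficients, and $[x^{\xi+\tau}]F_K=\dim L(\lambda)_\xi$. Hence
\[ \cN\big(x^\delta\ch L(\lambda)\big)=\partial^{\tau-\delta}\cN(F_K),\]
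which proves Theorem \ref{thm:super}.

\subsection{Realization of $\phi_\gamma$ as a self-intersection}\label{ss:class}

It remains to prove Proposition \ref{prop:key}. In this subsection we construct $\Phi$ and prove (i).

Let $\bar\gamma$ and $w$ be as in Subsection \ref{ss:KL}. Divide $\{1,\dots,N\}$ into consecutive intervals $J_1,\dots,J_r$ with $|J_i|=\bar\gamma_i+1$, and put
\[ j_i=\max J_i,\qquad \kappa=(0,1,\dots,\bar\gamma_1,\ 0,1,\dots,\bar\gamma_2,\ \dots,\ 0,1,\dots,\bar\gamma_r)\in\Z^N.\]
Let $T\subset B\subset P$ be the groups of diagonal, upper triangular, and block upper triangular matrices, the blocks being the $J_i$. Put $\cP=G/P$, with base point $o$, and let
\[ a=\dim\cB-\dim\cP=|\kappa|.\]

Let $\sigma\in\fS_N$ be the permutation whose one-line notation begins with $j_{w(1)},\dots,j_{w(r)}$ and continues with the sets $J_1\setminus\{j_1\},\dots,J_r\setminus\{j_r\}$, each written in decreasing order. Put $\ell=\ell(\sigma)$. The elements of every $J_i$ occur in decreasing order in $\sigma$, so the Schubert variety $Z=\overline{B\sigma B/B}\subset\cB$ is $P$-stable. Define subvarieties of $\cP\times\cB$ by
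\[ \cZ=\{(gP,b)\mid b\in gZ\},\qquad Y=\cZ\cap(\cP\times Z).\]

Since $\cZ$ is $G$-stable, the pair $(\cP\times\cB,\cZ)$ is Zariski locally a product over each of the two factors. Its fiber over $\cB$ is a Schubert variety of dimension $\ell-a$ in $\cP$. Thus $Y$ is locally the product of this fiber with $Z$. It is irreducible of dimension $2\ell-a$, and
\[ \cI_Y=\cI_\cZ\otimes\mathrm{pr}_\cB^*\cI_Z,\qquad m_Y=m_\cZ\otimes\mathrm{pr}_\cB^*m_Z.\]
Let $\iota\colon\cB\to\cP\times\cB$ be the inclusion of the fiber over $o$. The product structure over $\cP$ identifies $\iota^*(\cI_\cZ,m_\cZ)$ with $(\cI_Z,m_Z)$. Hence
\begin{equation}\label{eq:fiber}
\iota^*\cI_Y=\cI_Z\otimes\cI_Z,\qquad\iota^*m_Y=m_Z\otimes m_Z.
\end{equation}

Consider the linear form
\[ \tr\colon IH^*(Y)\xrightarrow{\ \iota^*\ }H^*(\cB,\cI_Z\otimes\cI_Z)\xrightarrow{\ m_Z\ }H^*(\cB)\xrightarrow{\ \int\ }\Q,\]
which is concentrated in degree $2\ell$. Define $v\in IH^{2\ell-2a}(Y)$ by $\langle v,u\rangle=\tr(u)$ for all $u$. Because $\tr$ factors through $\iota^*$, duality shows that $v$ lifts to a class with supports in the fiber over $o$. Put
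\[ \Psi(f)=(-1)^{\ell-a}\langle v,fv\rangle\qquad(f\in H^*(\cB)).\]
This form is concentrated in degree $2a$.

\begin{Lem}\label{lem:loc}
For $f\in\Q[t_1,\dots,t_N]$ we have
\[ \Psi(f)=\sum_{y\le\sigma}(-1)^{\ell-\ell(y)}P_{y,\sigma}(1)\,[t^{\kappa y}]f.\]
\end{Lem}

\begin{proof}
We may assume that $f$ is homogeneous of degree $a$. Write $R=H_T^*(\mathrm{pt})=\Q[z_1,\dots,z_N]$, choosing the generators so that $t_i$ restricts to $z_{y(i)}$ at the fixed point $yB$. Let $\F$ be the fraction field of $R$. The $T$-equivariant intersection cohomology of $Y$, and that of $Z$, is free over $R$ with a perfect Poincar\'e pairing \cite{GKM}. The definitions of $\tr$ and $v$ can therefore be made equivariantly. The equivariant value of $\langle v,fv\rangle$ has degree zero, so it equals the ordinary value.

For $y\le\sigma$, let $E_y$ be the equivariant cohomology of the stalk of $\cI_Z$ at $yB$, tensored with $\F$. The stalk is concentrated in even degrees, and $\dim_\F E_y=P_{y,\sigma}(1)$ by \cite{KL}. The morphism $m_Z$ induces a symmetric bilinear form $\beta_y$ on $E_y$. Let $\eu_y$ and $\eu_o$ be the Euler classes of the tangent spaces of $\cB$ at $yB$ and of $\cP$ at $o$. By the localization theorem, $\F\otimes_RIH_T^*(Z)$ is the orthogonal sum of the spaces $E_y$ with the forms $\beta_y/\eu_y$. In particular, each $\beta_y$ is nondegenerate.

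There is a similar orthogonal decomposition of $\F\otimes_RIH_T^*(Y)$, indexed by the fixed points of $Y$. By \eqref{eq:fiber}, the summand at $(o,yB)$ is $E_y\otimes E_y$, with the form $(\beta_y\otimes\beta_y)/(\eu_o\eu_y)$. Write $u_y$ for the component of $u$ in this summand. Regarding $\beta_y$ as a linear form on $E_y\otimes E_y$, we have
\[ \tr(u)=\sum_{y\le\sigma}\beta_y(u_y)/\eu_y.\]
It follows that $v_y=\eu_o\sum_ib_i\otimes b_i^*$, where $(b_i)$ and $(b_i^*)$ are dual bases for $\beta_y$. Hence
\[ \langle v,fv\rangle=\tr(fv)=\sum_{y\le\sigma}P_{y,\sigma}(1)\,f(z_{y(1)},\dots,z_{y(N)})\,\frac{\eu_o}{\eu_y}.\]

Let $\Delta=\prod_{i<j}(z_i-z_j)$, and let $\Delta_P$ be the product of those factors for which $i$ and $j$ lie in a common interval. Then $\eu_y=(-1)^{\ell(y)}\Delta$ and $\eu_o=\Delta/\Delta_P$, so
\[ \langle v,fv\rangle\,\Delta_P=\sum_{y\le\sigma}(-1)^{\ell(y)}P_{y,\sigma}(1)\,f(z_{y(1)},\dots,z_{y(N)}).\]
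Since $[z^\kappa]\Delta_P=(-1)^a$, the lemma follows by comparing the coefficients of $z^\kappa$.
\end{proof}

Put $\eta=-\sum_{l>r}(l-r)t_l$. This is the first Chern class of an admissible line bundle.

\begin{Lem}\label{lem:extract}
There is a constant $C>0$ such that $\Psi(f\eta^{a-|\gamma|})=C\phi_\gamma(f)$ for all $f\in\Q[t_1,\dots,t_r]$.
\end{Lem}

\begin{proof}
We may assume that $f$ is homogeneous of degree $|\gamma|$. The form $\eta$ involves only $t_{r+1},\dots,t_N$. So an element $y\le\sigma$ contributes to the sum in Lemma \ref{lem:loc} only if
\begin{equation}\label{eq:degree}
\kappa_{y(1)}+\dots+\kappa_{y(r)}=|\gamma|.
\end{equation}
Let $n_1<\dots<n_r$ be the increasing rearrangement of $y(1),\dots,y(r)$. Since $y\le\sigma$, we have $n_i\le j_i$. Thus $n_i\in J_{i'}$ for some $i'\le i$, and
\[ \kappa_{n_i}\le\bar\gamma_{i'}\le\bar\gamma_i.\]
By \eqref{eq:degree} all these inequalities are equalities. Each $n_i$ is then the maximum of its interval, and so $\{n_1,\dots,n_r\}=\{j_1,\dots,j_r\}$. In other words, $y$ lies in the coset $\sigma(\fS_r\times\fS_{N-r})$.

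Let $\sigma_0$ be the shortest element of this coset. Then $\sigma=\sigma_0(w,w')$, where $w'$ is the longest element of $W''=\fS_{\bar\gamma_1}\times\dots\times\fS_{\bar\gamma_r}\subset\fS_{N-r}$. Over the open cell in its image in the Grassmannian of $r$-planes, $Z$ is the product of that cell with the Schubert varieties of $w$ and $w'$. The last of these is smooth. Consequently, the elements $y\le\sigma$ in the coset are the $\sigma_0(u,u')$ with $u\le w$ and $u'\in W''$, and $P_{y,\sigma}=P_{u,w}$ for them.

We have $\kappa\sigma_0=(\bar\gamma,\kappa')$, where $\kappa'$ is the concatenation of the sequences $(0,\dots,\bar\gamma_i-1)$. By \eqref{eq:KL}, the sum in Lemma \ref{lem:loc} therefore factors as $C\phi_\gamma(f)$, with
\[ C=\sum_{u'\in W''}\sgn(w'u')\,[t^{\kappa'u'}]\eta^{a-|\gamma|}.\]
Here the coefficients are taken in the variables $t_{r+1},\dots,t_N$. Lemma \ref{lem:alt} shows that $C>0$.
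\end{proof}

We now define
\[ \Phi(f)=C^{-1}\Psi\big(f\eta^{a-|\gamma|}\big)\qquad(f\in H^*(\cB)).\]
Proposition \ref{prop:key} (i) holds by Lemma \ref{lem:extract}.

\subsection{A Hodge index theorem}\label{ss:index}

Let $\rho\colon X\to\cB$ be as in Proposition \ref{prop:key} (ii). By equivariance, $\rho$ is a locally trivial fibration with smooth connected fibers. Put
\[ d=\dim X-\dim\cP,\qquad I=\Psi\circ\rho_*\colon H^{2d}(X)\to\Q.\]
In this subsection, divisor classes have rational coefficients.

\begin{Lem}\label{lem:index}
Assume that $d\ge2$, and let $D_3,\dots,D_d$ be ample classes on $X$. Consider the form $Q(D,D')=I(DD'D_3\cdots D_d)$ on the divisor classes of $X$. Either $Q=0$, or there is a sign $\varepsilon$ such that $\varepsilon Q$ has exactly one positive eigenvalue and $\varepsilon Q(D,D')>0$ for all ample $D,D'$.
\end{Lem}

\begin{proof}
After rescaling, we may assume that $D_3,\dots,D_d$ are very ample. Let $S\subset X$ be the intersection of general members of their linear systems. Let $Z_S\subset S$ and $Y_S\subset\cP\times S$ be the inverse images of $Z$ and $Y$. By Bertini's theorems, $S$ is smooth, connected, and transverse to the inverse images of the Bruhat cells, and $Z_S$ is irreducible of dimension $\ell-a+2$.

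As before, $Y_S$ is locally the product of $Z_S$ with a Schubert variety of dimension $\ell-a$. Hence $Y_S$ is irreducible, and
\begin{equation}\label{eq:dimYS}
\dim Y_S=2\ell-2a+2=2\dim Z_S-2.
\end{equation}
The pairs $(\cI_{Z_S},m_{Z_S})$ and $(\cI_{Y_S},m_{Y_S})$ are the pullbacks of $(\cI_Z,m_Z)$ and $(\cI_Y,m_Y)$. If $v_S$ is the pullback of $v$, the projection formula gives
\[ Q(D,D')=(-1)^{\ell-a}\langle Dv_S,D'v_S\rangle.\]

Apply Proposition \ref{prop:HR} to the projection $\pi\colon Y_S\to\cP$ and the point $o$. By \eqref{eq:fiber}, the restriction of $\cI_{Y_S}$ to $\pi^{-1}(o)=Z_S$ is $\cI_{Z_S}\otimes\cI_{Z_S}$. Using \eqref{eq:dual} and \eqref{eq:dimYS}, we find
\[ A^i\cong H^{\dim Y_S-i}(S,\cI_{Z_S}\otimes\cI_{Z_S})^*\cong\Hom(\cI_{Z_S},\cI_{Z_S}[i+2]).\]
Therefore $\dim H^{-2}\le1$ and $H^i=0$ for $i<-2$. By duality, $H^i=0$ for $i>2$ as well.

The class $v_S$ has degree $\dim Y_S-2$ and lifts to a class with supports in $\pi^{-1}(o)$. Let $\bar v\in H^{-2}$ be the image of such a lift. Then
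\[ Q(D,D')=(-1)^{\ell-a}\langle D\bar v,D'\bar v\rangle.\]
If $\bar v=0$, then $Q=0$. Otherwise $\bar v$ spans $H^{-2}$, and so it is a Hodge class. An ample class $D$ on $X$ is $\pi$-ample on $Y_S$, and $D^3\bar v\in H^4=0$. By Proposition \ref{prop:HR} (iii) with $i=1$, there is a sign $\varepsilon$, independent of $D$, such that $\varepsilon Q(D,D)>0$.

Suppose that $D$ is ample and $D'$ is any divisor class with $Q(D,D')=0$. Since $H^2$ is dual to $H^{-2}=\Q\bar v$, this means that $DD'\bar v=0$. Thus $D'\bar v\in H^0$ is a Hodge class killed by $D$. Proposition \ref{prop:HR} (iii) with $i=0$ gives $\varepsilon Q(D',D')\le0$. Hence $\varepsilon Q$ has exactly one positive eigenvalue.

Finally, suppose that $D$ and $D'$ are ample and $\varepsilon Q(D,D')\le0$. Then $D''=D'+cD$ is $Q$-orthogonal to $D$ for some rational $c\ge0$, so $\varepsilon Q(D'',D'')\le0$. This is impossible because $D''$ is ample.
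\end{proof}

\begin{Lem}\label{lem:vol}
For nef classes $\zeta_1,\dots,\zeta_s$ on $X$, the polynomial $I\big((x_1\zeta_1+\dots+x_s\zeta_s)^d\big)$ is Lorentzian.
\end{Lem}

\begin{proof}
We may assume that $d\ge2$. Indeed, the statement for $X$ follows from that for $X\times\PP^2$, by differentiating twice in the variable of the hyperplane class and then setting this variable equal to zero.

Let $D_1,\dots,D_d$ be ample. By Lemma \ref{lem:index}, the sign of $I(D_1\cdots D_d)$, which may a priori be zero, is unchanged when one factor is replaced by another ample class. It is therefore the same for all choices of $D_1,\dots,D_d$.

To determine this sign, take $D=c_1t_1+\dots+c_rt_r$ with $c_1\gg\dots\gg c_r\gg0$. Then
\[ \phi_\gamma(D^{|\gamma|})=\frac{|\gamma|!}{\gamma!}\sum_\beta p_{\gamma\beta}\,c^\beta>0,\]
because the lexicographically leading term of the sum is $c^\gamma$. Let $D'$ be ample on $X$. The fibers of $\rho$ have dimension $d-a$, so Lemma \ref{lem:extract} gives
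\[ I\big(D^{|\gamma|}\,\eta^{a-|\gamma|}\,(D')^{d-a}\big)>0.\]
All the factors here are nef, and hence are limits of ample classes. The common sign is therefore positive.

If the $\zeta_j$ are ample, it follows that all coefficients of our polynomial are positive. By Lemma \ref{lem:index}, each of its derivatives of order $d-2$ has at most one positive eigenvalue. So the polynomial is Lorentzian. The nef case follows by passing to the limit.
\end{proof}

We can now prove Proposition \ref{prop:key} (ii). Let $\cS_j$ be the kernel of the surjection
\[ \big(H^0(X,\cE_j)\oplus\C\big)\otimes\cO_X\to\cE_j\]
which is the evaluation map on the first summand and zero on the second. It is an equivariant bundle of some rank $k_j\ge1$. Let $X'$ be the fiber product over $X$ of the bundles of lines in $\cS_1,\dots,\cS_s$. This is again a smooth connected projective $G$-variety over $\cB$.

The class $\zeta_j=c_1(\cO(1))$ of the $j$-th factor is nef, since $\cS_j$ is a subbundle of a trivial bundle. As $c(\cS_j;x)^{-1}=c(\cE_j;x)$, the class $\prod_j\zeta_j^{k_j-1+\nu_j}$ pushes forward to $\prod_jc_{\nu_j}(\cE_j)$ on $X$. Apply Lemma \ref{lem:vol} to $X'$, and differentiate $k_j-1$ times in each $x_j$. We conclude that
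\[ \sum_{\nu\in\Z^s_{\ge0}}\Psi\rho_*\big(c_{\nu_1}(\cE_1)\cdots c_{\nu_s}(\cE_s)\big)\frac{x^\nu}{\nu!}\]
is Lorentzian for every list of admissible bundles.

To insert a fixed factor $c_i(\cE)$ with $\cE$ admissible, add $\cE$ to the list, differentiate $i$ times in its variable, and set that variable equal to zero. Doing this for each factor of $\Omega\,\eta^{a-|\gamma|}$ and dividing by $C$ gives Proposition \ref{prop:key} (ii). This finishes the proof of Theorems \ref{thm:aff} and \ref{thm:super}.

\end{document}
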